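# Optimal rigidity of almost-umbilical submanifolds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the De Lellis–Müller rigidity theorem for nearly umbilical surfaces to every dimension and codimension, with no convexity assumption and no a priori curvature bound. Every closed connected oriented hypersurface of $\mathbb R^{n+1}$ satisfies $\inf_\lambda\|h-\lambda g\|_p\le C(n)\,p\,\|\mathring A\|_p$ for $n\le p<\infty$. Both the range of $p$ and the growth in $p$ are optimal. In any codimension, the conformally invariant norm $\|\mathring A\|_n$ controls the Hausdorff distance to a round sphere linearly. If this norm is small, it also controls the $W^{2,n}$ and bi-Lipschitz distances linearly, and mean curvature flow contracts the submanifold to a round point. This proves a differentiable sphere theorem conjectured by Xu and Zhao.

## 1. Introduction

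Let $F:M^n\to\mathbb R^N$ be a smooth immersion of a closed connected manifold, $n\ge2$. Let $g$ be the induced metric and $A=\nabla^2F$ the vector-valued second fundamental form. Put
$$H=\tfrac1n\operatorname{tr}A,\qquad \mathring A=A-Hg,\qquad \delta=\|\mathring A\|_{L^n(M)}.$$
The number $\delta$ is invariant under conformal changes of the ambient metric. Let $o$ and $R$ be the centre and radius of the smallest closed ball containing $F(M)$.

**The constants $C,c,\varepsilon>0$ depend only on $n$.** In particular, they do not depend on $N$ or $p$.

The Nabelpunktsatz says that $F(M)$ is a round sphere if $\mathring A=0$. We ask whether an integral norm of $\mathring A$ alone controls the distance from a sphere.

### Previous results

For surfaces in $\mathbb R^3$ with scalar second fundamental form $h$, De Lellis and Müller [DM1, DM2] proved $\inf_\lambda\|h-\lambda g\|_2\le C\|\mathring A\|_2$. For small $\delta$ they also found a parametrization that is $O(\delta)$-close to a round one in $W^{2,2}$, with metric $O(\delta)$-close in $L^\infty$. Lamm and Schätzle [LS] extended these results to surfaces in $\mathbb R^N$.

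For $n\ge3$, all estimates known to me need a further hypothesis.

* For hypersurfaces of unit area and $p>n$, Perez [P] proved $\inf_\lambda\|h-\lambda g\|_p\le C'\|\mathring A\|_p$, where $C'$ depends on a bound for $\|A\|_p$.
* Under the same hypotheses, Roth and Scheuer [RS] bounded the Hausdorff distance to a sphere by a power $\|\mathring A\|_p^\alpha$. They point out that their constant depends on the size of the curvature, and they show that $\alpha>1$ is impossible.
* De Rosa and Gioffrè [DG2] obtained a linear $W^{2,p}$ estimate, again for $p>n$ and with a bound on $\|A\|_p$.
* For $p\le n$ there are estimates under convexity assumptions [P, DG1].

Shiohama and Xu proved that $M$ is homeomorphic to a sphere if $\delta$ is below a dimensional constant (see [LXZ, Theorem 1.3]). Xu and Zhao conjectured that it is then diffeomorphic to the standard sphere (see [LXZ, Conjecture 1.4] and the open problems in [LXYZ, §5]). The convergence theorems for mean curvature flow in [LXYZ, LXZ] require control of a supercritical norm of the curvature.

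### New results

**Theorem A.** *For every $p\in[n,\infty)$,*
$$\big\|A+R^{-2}(F-o)\,g\big\|_p\le C\,p\,\|\mathring A\|_p .$$
*If $M$ is an oriented hypersurface, then for one of the two unit normals*
$$\|h-R^{-1}g\|_p\le C\,p\,\|\mathring A\|_p .$$

**Theorem B.** *There is a round $n$-sphere $S$ with centre $o$ and radius $R$ such that*
$$d_{\mathcal H}(F(M),S)\le C R\,\delta .$$

These two theorems have no smallness assumption.

**Theorem C.** *If $\delta\le\varepsilon$, then $F$ is an embedding, and mean curvature flow contracts it to a round point in finite time. In particular, $M$ is diffeomorphic to the standard sphere.*

By conformal invariance, the last conclusion holds for submanifolds of any simply connected space form. This proves the Xu–Zhao conjecture.

**Theorem D.** *If $\delta\le\varepsilon$ and $R=1$, there is a diffeomorphism $\psi:S\to F(M)$ with*
$$\|\psi-\mathrm{id}\|_{W^{2,n}(S)}+\|\psi-\mathrm{id}\|_{L^\infty(S)}+\|\psi^*g-g_S\|_{L^\infty(S)}\le C\delta .$$

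Thus the bubbling that occurs for $p<n$ does not occur at $p=n$. Section 7 shows that Theorems A and B are sharp.

When $|M|=1$, Theorem A and (3.7) below give $\|A\|_p\le C(1+p\|\mathring A\|_p)$. So the curvature bound assumed in [P, RS, DG2] is redundant. Combining this with Theorem B and the trivial bound $d_{\mathcal H}\le2R$ gives
$$d_{\mathcal H}(F(M),S)\le C\,p\,R\,\frac{\|\mathring A\|_p}{\|H\|_p}\qquad(p\ge n).$$
This is the Roth–Scheuer estimate with the optimal exponent $\alpha=1$ and a constant independent of $M$.

### Method and credits

The main step is Proposition 2.2: on a noncompact properly immersed submanifold with $A\in L^p$, $p>n$, one has $\|H\|_p\le17\frac pn\|\mathring A\|_p$. The reason is that a distance function has no more local maxima than saddles, and saddles are controlled by $\mathring A$. Inverting a closed submanifold at one of its points gives a two-point inequality, from which Theorems A and B follow.

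Counting critical points by curvature integrals goes back to Chern, Lashof and Kuiper, and related inequalities for Hessians appear in Šverák's work [Š]. For $n=p=2$ the two-point inequality follows from Simon's monotonicity formula, and the idea of deriving rigidity from it is due to Lamm and Schätzle [LS]. For Theorem D we integrate an almost closed orthonormal coframe, in the spirit of Hélein's moving frames and of [HK], using an estimate of Bourgain and Brezis.

Besides textbook material, we use three results.

**(MS)** [MS]. For Lipschitz $f\ge0$ on $M$, $\ \|f\|_{n/(n-1)}\le C\int_M(|\nabla f|+|H|f)$.

**(AB)** [AB]. If $H\ne0$ and $|\mathring A|^2\le\frac23|H|^2$ everywhere, then mean curvature flow contracts $M$ to a point in finite time, and the rescaled immersions converge smoothly to an embedding onto a round $n$-sphere. This is a special case of the main theorem of [AB].

**(BB)** [BB]. If $\beta$ is a smooth compactly supported 1-form on $\mathbb R^n$, $n\ge2$, there is a 1-form $Y$ with $dY=d\beta$ and $\|Y\|_\infty+\|\nabla Y\|_n\le C\|\nabla\beta\|_n$.

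We write $x$ both for a point of $M$ and for its image. The superscripts $\top$ and $\perp$ denote tangential and normal parts at $x$. Tensors and matrices carry the Hilbert–Schmidt norm.

## 2. A Morse-theoretic inequality

**Lemma 2.1.** *Let $f$ be a proper Morse function, bounded below, on a connected $n$-manifold $\Sigma$ without boundary. Let $\mu_j(r)$ be the number of critical points of index $j$ in $\{f\le r\}$. Then $\mu_n(r)\le\mu_{n-1}(r)$ if $\Sigma$ is noncompact, and $\mu_n(r)\le\mu_{n-1}(r)+1$ if $\Sigma$ is compact.*

*Proof.* We may assume that $r$ is a regular value. The compact manifold $\{f\le r\}$ has the homotopy type of a complex with $\mu_j(r)$ cells of dimension $j$. Hence
$$\mu_n(r)-\mu_{n-1}(r)\le\dim H_n(\{f\le r\};\mathbb Z_2).$$
The right side is the number of components without boundary. Such a component must be all of $\Sigma$. ∎

For an immersed $\Sigma^n\to\mathbb R^N$, put $k=N-n$ and let $U$ be the unit normal bundle, with measure $d\nu\,dx$. For $(x,\nu)\in U$, let $\kappa_1\le\dots\le\kappa_n$ be the eigenvalues of $\langle A,\nu\rangle$, and put $\omega=\kappa_n-\kappa_1$. Then
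$$\langle H,\nu\rangle^+\le\kappa_n^+\le\kappa_1^++\omega. \tag{2.1}$$
Define $\gamma_p$ by $\gamma_p^p=\int_{\mathbb S^{k-1}}(\nu_1^+)^p\,d\nu$. For $p\ge2$,
$$\|\langle H,\nu\rangle^+\|_{L^p(U)}=\gamma_p\|H\|_p,\qquad \|\omega\|_{L^p(U)}\le2\gamma_p\|\mathring A\|_p. \tag{2.2}$$
The identity follows from rotation invariance. For the inequality, use $\omega^2\le2\sum_{i,j}\langle\mathring A_{ij},\nu\rangle^2$ and the triangle inequality in $L^{p/2}(\mathbb S^{k-1})$.

**Proposition 2.2.** *Let $\Sigma^n\to\mathbb R^N$ be a proper immersion of a connected noncompact manifold without boundary. If $n<p<\infty$ and $A\in L^p$, then*
$$\|H\|_p\le17\,\frac pn\,\|\mathring A\|_p.$$

*Proof.* For almost every $z\in\mathbb R^N$, the function $\frac12|x-z|^2$ is a positive proper Morse function. Its critical points correspond to the solutions of $z=x+s\nu$ with $(x,\nu)\in U$ and $s>0$. The Hessian there is $g-s\langle A,\nu\rangle$. So the index is $n$ when $s\kappa_1>1$, and it is $n-1$ when $s\kappa_1<1<s\kappa_2$.

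The function $s^{-p-k}$ decreases to zero, so Lemma 2.1 gives
$$\sum_{\text{index }n}|x-z|^{-p-k}\le\sum_{\text{index }n-1}|x-z|^{-p-k}.$$
Integrate over $z$. The map $(x,\nu,s)\mapsto x+s\nu$ has Jacobian $s^{k-1}\prod_i|1-s\kappa_i|$. The area formula and the substitution $t=1/s$ give
$$\int_U\int_{0<t<\kappa_1}\prod_i(\kappa_i-t)\,t^{p-n-1}dt\ \le\ \int_U\int_{\kappa_1^+<t<\kappa_2}\prod_i|\kappa_i-t|\,t^{p-n-1}dt .$$
Each factor $\kappa_i-t$ on the left is at least $\kappa_1-t$. Each factor $|\kappa_i-t|$ on the right is at most $\omega$. Evaluating the beta integral, we obtain
$$\int_U(\kappa_1^+)^p\le\binom pn\int_U\omega^n(\kappa_n^+)^{p-n},\qquad \binom pn=\frac{p(p-1)\cdots(p-n+1)}{n!}\le\Big(\frac{ep}n\Big)^n .$$

The norms $\alpha=\|\kappa_1^+\|_{L^p(U)}$ and $\beta=\|\omega\|_{L^p(U)}$ are finite. By (2.1) and Hölder's inequality,
$$\alpha^p\le(ep/n)^n\beta^n(\alpha+\beta)^{p-n}.$$
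If $\alpha>p\beta/n$, then $(1+\beta/\alpha)^{p-n}\le e^n$. Hence $\alpha\le e^2p\beta/n$ in every case. Now (2.1) and (2.2) give
$$\gamma_p\|H\|_p\le\alpha+\beta\le2(e^2+1)\tfrac pn\,\gamma_p\|\mathring A\|_p,$$
and $2(e^2+1)<17$. ∎

We return to the closed manifold $M$. For $y\in\mathbb R^N$ put
$$\iota_y(x)=\frac{x-y}{|x-y|^2},\qquad K_y(x)=\frac{2(y-x)^\perp}{|x-y|^2}.$$
Mark the quantities of the inverted immersion $\iota_y\circ F$ with a tilde. The usual formulas for a conformal change of metric read
$$\tilde g=|x-y|^{-4}g,\qquad|\tilde H|=|x-y|^2|H-K_y|,\qquad|\mathring{\tilde A}|_{\tilde g}=|x-y|^2|\mathring A|. \tag{2.3}$$

**Proposition 2.3 (two-point inequality).** *For every $y\in F(M)$ and $p\in[n,\infty)$,*
$$\int_M|H-K_y|^p\,|x-y|^{2(p-n)}dx\le\Big(\frac{17p}n\Big)^p\int_M|\mathring A|^p\,|x-y|^{2(p-n)}dx.$$

*Proof.* The set $F^{-1}(y)$ is finite and $n\ge2$. So $\Sigma=M\setminus F^{-1}(y)$ is connected and noncompact, and $\iota_y\circ F$ is proper on $\Sigma$. Taylor expansion near each preimage of $y$ shows that $K_y$ is bounded. By (2.3), $\tilde A\in L^p$.

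For $p>n$ the claim is now Proposition 2.2 for the inverted immersion. The case $p=n$ follows by letting $p\downarrow n$. ∎

Put $v_n=|\mathbb S^n|^{1/n}$. The lower bound in the next lemma is the Willmore–Chen inequality, and the last assertion follows an idea of Li and Yau.

**Lemma 2.4.** *We have $v_n\le\|H\|_n\le v_n+4\delta$. If $4\delta<(2^{1/n}-1)v_n$, then $F$ is an embedding.*

*Proof.* For almost every $v\in\mathbb S^{N-1}$, the function $-\langle x,v\rangle$ is Morse, and $1\le\mu_n\le1+\mu_{n-1}$. The Gauss map $U\to\mathbb S^{N-1}$ has Jacobian $\prod|\kappa_i|$. Integrating over $v$ gives
$$|\mathbb S^{N-1}|\le\int_{\{\kappa_1>0\}}\prod_i\kappa_i\le|\mathbb S^{N-1}|+\int_U\omega^n .$$
For a round sphere this says $|\mathbb S^{N-1}|=(\gamma_nv_n)^n$. The left inequality and the AM–GM inequality give $\|H\|_n\ge v_n$. The right one gives $\|\kappa_1^+\|_{L^n(U)}\le\gamma_n(v_n+2\delta)$. Then (2.1) and (2.2) give the upper bound.

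Suppose $y$ has two preimages. Regard $M$ as immersed in $\mathbb R^{N+1}$ and invert at $z=y+re_{N+1}$, which preserves $\delta$. The last component of $K_z-H$ is $2r/(r^2+|x-y|^2)$. By (2.3),
$$(v_n+4\delta)^n\ge\int_M|H-K_z|^n\ge\int_M\Big(\frac{2r}{r^2+|x-y|^2}\Big)^n dx.$$
As $r\to0$, each sheet through $y$ contributes $\int_{\mathbb R^n}2^n(1+|w|^2)^{-n}dw=v_n^n$. Hence $v_n+4\delta\ge2^{1/n}v_n$. ∎

## 3. Proof of Theorem A

Normalize $o=0$ and $R=1$. Write $\operatorname{av}f=|M|^{-1}\int_Mf$ and $[f]_p=(\operatorname{av}|f|^p)^{1/p}$. Put
$$\eta=p\,[\mathring A]_p,\qquad u(x)=1-|x|^2\ge0,\qquad B=A+xg,$$
$$E(x,y)=|x-y|^2H(x)-2(y-x)^\perp.$$
Since $|x-y|\le2$ on $M$, Proposition 2.3 gives
$$[E(\cdot,y)]_p\le C\eta\qquad\text{for every }y\in M. \tag{3.1}$$

**Step 1: an approximate formula for $H$.** The unit ball is the smallest ball containing $F(M)$. So there are points $y_i\in F(M)$ with $|y_i|=1$ and weights $a_i\ge0$ with $\sum a_i=1$ and $\sum a_iy_i=0$. Then $\sum a_iE(x,y_i)=(1+|x|^2)H+2x^\perp$, and therefore
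$$[H-H_0]_p\le C\eta,\qquad H_0:=-\frac{2x^\perp}{1+|x|^2}. \tag{3.2}$$
Define $\sigma:M\to[0,1]$ by
$$\sigma^2=1-|H_0|^2=\frac{u^2+4|x^\top|^2}{(1+|x|^2)^2}.$$
Since $H_0+x=x^\top-ux^\perp/(1+|x|^2)$, we have
$$u\le2\sigma,\qquad|x^\top|\le\sigma,\qquad|H_0+x|\le\sigma,\qquad1-|x^\perp|^2\le3\sigma. \tag{3.3}$$

We will show that $[\sigma]_p\le C\eta$. Since $\sigma\le1$, we may assume in Steps 2 and 3 that $\eta\le\eta_0$, for a small $\eta_0=\eta_0(n)$.

**Step 2: $M$ is not close to an $n$-plane.** Integrating $\Delta|x|^2=2n(1+\langle H,x\rangle)$ and using (3.2) gives
$$\operatorname{av}\frac{u+2|x^\top|^2}{1+|x|^2}=\operatorname{av}(1+\langle H_0,x\rangle)\le C\eta.$$
Together with (3.2), (3.3) and $\int_MH=0$, this yields
$$\operatorname{av}u\le C\eta,\qquad \operatorname{av}\sigma+\operatorname{av}|H+x|+|\operatorname{av}x|\le C\sqrt\eta. \tag{3.4}$$

Let $e$ be a constant unit vector. Integration by parts gives
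$$\operatorname{av}|e^\top|^2=-n\operatorname{av}\big(\langle H,e\rangle\langle x,e\rangle\big)\ge n\operatorname{av}\langle x,e\rangle^2-C\sqrt\eta.$$
Also $|e^\perp|^2\ge\langle x^\perp,e\rangle^2\ge\langle x,e\rangle^2-2\sigma$. Adding these, we find
$$\operatorname{av}\langle x,e\rangle^2\le\frac1{n+1}+C\sqrt\eta.$$

Let $W=w+\operatorname{span}(e_1,\dots,e_n)$, where the $e_i$ are orthonormal and orthogonal to $w$. Then
$$\operatorname{dist}(x,W)^2=|x|^2-\sum_i\langle x,e_i\rangle^2-2\langle x,w\rangle+|w|^2.$$
The last two terms together have average at least $-|\operatorname{av}x|^2$. So, if $\eta_0$ is small,
$$\operatorname{av}\operatorname{dist}(\cdot,W)^2\ge\frac1{2(n+1)}\quad\text{for every affine subspace }W\text{ with }\dim W\le n. \tag{3.5}$$

By (3.4), we can choose $\Lambda=\Lambda(n)$ so that $G=\{u\le\Lambda\eta\}$ satisfies $|M\setminus G|\le|M|/(4n+4)$. If $W$ is a linear subspace, then $\operatorname{dist}(\cdot,W)\le1$ on $M$. Hence, for linear $W$ of dimension at most $n$,
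$$\frac1{|M|}\int_G\operatorname{dist}(y,W)^2dy\ge\frac1{4(n+1)}.$$

**Step 3: the linear estimate.** Fix $x\in M$. Define a linear map $L$ from $\mathbb R^N$ to the normal space at $x$ by $Ly=y^\perp+\langle x,y\rangle H_0$. Expanding $|x-y|^2=1+|x|^2-u(y)-2\langle x,y\rangle$ gives
$$E(x,y)=|x-y|^2(H-H_0)-u(y)H_0-2Ly.$$
For a normal vector $\xi$ we have $L^*\xi=\xi+\langle H_0,\xi\rangle x$ and $2\langle x,\xi\rangle=-(1+|x|^2)\langle H_0,\xi\rangle$. Therefore
$$|L^*\xi|^2=|\xi|^2-\langle H_0,\xi\rangle^2\ge\sigma(x)^2|\xi|^2.$$
If $\sigma(x)>0$, it follows that $\ker L$ has dimension $n$ and $|Ly|\ge\sigma(x)\operatorname{dist}(y,\ker L)$. Integrating the square of this inequality over $y\in G$, we get
$$\sigma(x)\le C\big([E(x,\cdot)]_p+|H-H_0|(x)+\eta\big).$$
By Fubini's theorem, (3.1) and (3.2), we conclude that $[\sigma]_p\le C\eta$.

Since $B=\mathring A+(H+x)g$, we have proved, for every value of $\eta$,
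$$\|b\|_p\le Cp\|\mathring A\|_p,\qquad b:=|B|+\sigma. \tag{3.6}$$
This contains the first assertion of Theorem A.

We also record an area estimate. From $|M|=-\int\langle H,x\rangle$ we get $|M|^{1/n}\le\|H\|_n$. From (3.6) with $p=n$ we get $\|H\|_n\le|M|^{1/n}+C\delta$. By Lemma 2.4, in scale-invariant form,
$$v_n-C\delta\le|M|^{1/n}/R\le v_n+4\delta. \tag{3.7}$$

**Step 4: hypersurfaces.** Let $\nu$ be a unit normal, $h=-\langle A,\nu\rangle$, $\tau=\langle x,\nu\rangle$ and $M_-=\{\tau<0\}$. We have $|h-\tau g|\le|B|$ and $1-|\tau|\le1-\tau^2\le3\sigma$. Hence
$$\|h-g\|_p\le C\|b\|_p+C|M_-|^{1/p}.$$
It remains to show that $|M_-|^{1/p}\le Cp\|\mathring A\|_p=C\eta|M|^{1/p}$. Again we may assume that $\eta$ is small.

By Hölder's inequality and (3.7), $\delta\le(v_n+4\delta)\eta$. Thus $\delta\le C\eta$, $|M|\le C$, and $M$ is embedded. Choose $\nu$ to be the outer normal.

Let $\Gamma$ be the set of points whose tangent plane supports $M$. Then $\nu(\Gamma)=\mathbb S^n$ and $h\ge0$ on $\Gamma$. So $\int_\Gamma|H|^n\ge\int_\Gamma\det h\ge v_n^n$. Also $\tau\ge0$ on $\Gamma$, because $0$ lies in the convex hull of $M$. Lemma 2.4 now gives $\int_{M_-}|H|^n\le C\delta$.

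Apply (MS) to $f=\min\{1,\max\{0,-2\tau\}\}$. This function vanishes outside $M_-$, so the term containing $H$ can be absorbed by Hölder's inequality. Put $Z=\{-\frac12\le\tau\le0\}$. Since $|\nabla\tau|\le|A|$,
$$|M_-|\le|Z|+\int_Mf\le|Z|+C\int_M|\nabla f|\le C\int_Z(1+|A|).$$
On $Z$ we have $b\ge\sigma\ge\frac14$, so $1+|A|\le Cb\le C(4b)^p$. Thus $|M_-|^{1/p}\le C\|b\|_p$, and (3.6) completes the proof. ∎

## 4. Proof of Theorem B

Keep the normalization and take $p=n$. Any two nonempty subsets of the unit ball are at Hausdorff distance at most $2$, so we may assume that $\delta$ is small. By (3.7), $c\le|M|\le C$ and $\eta\le C\delta$. In particular, (3.5) holds.

**Step 1: $M$ is close to a sphere.** Let $P(x)$ be the orthogonal projection onto the tangent space at $x$, and put $Q(x)=P(x)+x\otimes x$. We have $H=-x+O(b)$, $x^\perp=x+O(b)$ and $u=O(b)$. Hence, for $x,y\in M$,
$$E(x,y)=u(y)\,x-2\big(y-Q(x)y\big)+O(b(x)).$$
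Moreover, $\langle y-Q(x)y,x\rangle=\langle y,u(x)x-x^\top\rangle=O(b(x))$. Taking the inner product of the displayed identity with $x$ therefore bounds $u(y)$, and we obtain
$$u(y)+|y-Q(x)y|\le C\big(|E(x,y)|+b(x)\big).$$
By (3.1) and (3.6),
$$u(y)+\|y-Q(\cdot)y\|_n\le C\delta\qquad\text{for every }y\in M. \tag{4.1}$$

By (3.5), we can choose $y_0,\dots,y_n\in F(M)$ successively so that each has distance at least $c$ from the linear span of its predecessors. Let $V$ be their span and $\Pi$ the orthogonal projection onto $V$. Every unit vector in $V$ is a combination of the $y_i$ with coefficients bounded by $C$. So (4.1) gives $\|(I-Q)\Pi\|_n\le C\delta$.

Where $\sigma\le\frac14$, the matrix $Q$ is within $C\sigma$ of the orthogonal projection $\Pi'$ onto $T_xM\oplus\mathbb Rx^\perp$. Both $\Pi$ and $\Pi'$ have rank $n+1$, so $|\Pi'-\Pi|^2=2|(I-\Pi')\Pi|^2$. Where $\sigma>\frac14$, we have $|Q-\Pi|\le C\le4C\sigma$. Consequently
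$$\|Q-\Pi\|_n\le C\delta. \tag{4.2}$$

Let $S$ be the unit sphere of $V$. By (4.1) and (4.2), $u(y)+|y-\Pi y|\le C\delta$ for every $y\in M$. Thus
$$\ell:=\max_{y\in M}\operatorname{dist}(y,S)\le C\delta.$$

**Step 2: every point of $S$ is close to $M$.** Let $z\in S$ and $d=\operatorname{dist}(z,F(M))$. We may assume $d>2\ell$. Invert at $z$ and use
$$|\iota_z(x)-\iota_z(x')|=\frac{|x-x'|}{|x-z|\,|x'-z|}.$$
The inverted submanifold lies within distance $2\ell/d^2$ of the affine $n$-plane $\iota_z(S\setminus\{z\})$.

Choose $x_0\in M$ with $|x_0-z|=d$. Since $R=1$, there is $x_1\in M$ with $|x_1-x_0|\ge1$. Their images are at least $1/(2d)$ apart. So the inverted submanifold has circumradius at least $1/(4d)$.

Inversion preserves $\delta$, so (3.5) applies to the inverted submanifold after rescaling. It gives $c/d\le2\ell/d^2$. Hence $d\le C\ell\le C\delta$. ∎

## 5. Proof of Theorem C

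Embeddedness was proved in Lemma 2.4. Normalize $R=1$, and let $F_t$ solve $\partial_tF_t=nH$ with $F_0=F$. Let $o(t)$, $R(t)$, $\delta(t)$ be the corresponding quantities, and put $B=A+R(t)^{-2}(F_t-o(t))g$.

We use the following standard facts (see [AB] and [LXZ, §2]). The flow continues as long as $|A|$ stays bounded, and the area element is nonincreasing. With Greek indices referring to an orthonormal normal frame,
$$(\partial_t-\Delta)|\mathring A|^2=-2|\nabla\mathring A|^2+2\sum_{\alpha,\beta}\Big(\langle\mathring A^\alpha,\mathring A^\beta\rangle^2+\big|[\mathring A^\alpha,\mathring A^\beta]\big|^2\Big)+2n|\langle\mathring A,H\rangle|^2 .$$
In particular,
$$(\partial_t-\Delta)|\mathring A|^2\le-2|\nabla\mathring A|^2+10|A|^2|\mathring A|^2. \tag{5.1}$$
Finally, if $t|A|^2\le1$ on $[0,T]$, then $|\nabla A|\le C/t$ on $(0,T]$. This is the usual Bernstein estimate. Its constant is independent of $N$, because the reaction terms in the equations for $|A|^2$ and $|\nabla A|^2$ are contractions with universal coefficients.

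Put $t_*=1/(64n)$, and let $\delta_1=\delta_1(n)$ be a small constant, fixed in Step 1. Suppose that the flow is smooth on $[0,T]$, with $T\le t_*$, and that
$$\delta(t)\le\delta_1,\qquad t|A|^2\le1\qquad\text{on }[0,T]. \tag{5.2}$$
This holds for small $T>0$ if $\varepsilon<\delta_1$. We will improve both bounds. The speed is at most $\sqrt{n/t}$, so $|F_t-F_0|\le\frac14$ and $\frac34\le R(t)\le\frac54$.

**Step 1: $\delta(t)\le C\delta$.** Put
$$w=|\mathring A|,\qquad\mathcal G=\int w^{n-2}|\nabla w|^2,\qquad\mathcal J=\int|A|^2w^n.$$
By (5.1), Kato's inequality and $\int w^{n-2}\Delta w^2\le0$,
$$\frac d{dt}\int w^n\le-n\,\mathcal G+5n\,\mathcal J.$$
We have $|A|\le C+|B|$. Hölder's inequality and Theorem A with $p=n+2$ give
$$\mathcal J\le C\int w^n+2\|B\|_{n+2}^2\|w\|_{n+2}^n\le C\int w^n+C\int w^{n+2}.$$

Apply (MS) to $w^a$ with $a=(n+2)(n-1)/n$. Note that $2a-n=(n+2)(1-\frac2n)+2$. The Cauchy–Schwarz and Hölder inequalities give
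$$\Big(\int w^{n+2}\Big)^{1-\frac1n}\le C(\mathcal G+\mathcal J)^{\frac12}\Big(\int w^{2a-n}\Big)^{\frac12}\le C(\mathcal G+\mathcal J)^{\frac12}\,\delta(t)\Big(\int w^{n+2}\Big)^{\frac12-\frac1n}.$$
Thus $\int w^{n+2}\le C\delta_1^2(\mathcal G+\mathcal J)$. Fix $\delta_1$ so small that these estimates imply $5\mathcal J\le\mathcal G+C\int w^n$. Then $\frac d{dt}\int w^n\le C\int w^n$, and so $\delta(t)\le C\delta$ on $[0,T]$.

**Step 2: a pointwise bound.** Fix $t\in(0,T]$ and let $\mu=\max|B|$ at time $t$. Then $\mu\le C/\sqrt t$, and $|B|$ is Lipschitz with constant $C/t$. So $|B|\ge\mu/2$ on an intrinsic ball of radius $c\mu t$.

Since $|A|\le1/\sqrt t$, the submanifold is a graph of small slope at this scale if $c$ is small. The ball therefore has volume at least $c(\mu t)^n$. Theorem A with $p=n$ gives $c\mu^2t\le\|B\|_n\le C\delta$, that is,
$$|B|\le C\sqrt{\delta/t}. \tag{5.3}$$
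It follows that
$$\sqrt t\,|A|\le\frac{\sqrt{nt}}{R(t)}+C\sqrt\delta\le\frac16+C\sqrt\delta .$$

**Step 3: conclusion.** For small $\varepsilon$, Steps 1 and 2 strictly improve (5.2). By continuity and the continuation criterion, the flow is smooth on $[0,t_*]$ and all the estimates above hold there.

At time $t_*$, (5.3) gives $|\mathring A|\le|B|\le C\sqrt\delta$. By Theorem B,
$$|H|\ge R(t_*)^{-2}|F_{t_*}-o(t_*)|-|B|\ge\tfrac12 .$$
So (AB) applies to $F_{t_*}$. ∎

## 6. Proof of Theorem D

We first transfer (BB) to the sphere.

**Lemma 6.1.** *For every smooth 1-form $\alpha$ on $\mathbb S^n$ there is a smooth function $f$ with*
$$\|\alpha-df\|_\infty+\|\nabla(\alpha-df)\|_n\le C\|d\alpha\|_n.$$

*Proof.* There are no nonzero harmonic 1-forms on $\mathbb S^n$. So Hodge theory gives $\alpha=df_0+\beta$, with $f_0,\beta$ smooth and $\|\beta\|_{W^{1,n}}\le C\|d\alpha\|_n$. By a partition of unity, it suffices to treat a form $\beta\neq0$ supported in a coordinate ball, with right side $C\|\beta\|_{W^{1,n}}$.

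Take $Y$ from (BB) and write $\beta-Y=d\varphi$, where $\varphi$ has mean zero on the doubled ball. On that ball, $\varphi$ is bounded in $W^{2,n}\subset L^\infty$ by $C\|\beta\|_{W^{1,n}}$. Let $\zeta$ be a cutoff supported there and equal to $1$ on the original ball. Then $\beta-d(\zeta\varphi)=\zeta Y-\varphi\,d\zeta$ satisfies the required bound. Since $\beta$ is smooth, the bound persists when $\zeta\varphi$ is replaced by a sufficiently fine mollification. ∎

Call a metric $g_0$ on $M$ *round* if $(M,g_0)$ is isometric to the unit sphere. Define
$$\mathcal D(g_0,g)=\|g_0-g\|_\infty+\|\nabla g_0\|_n,$$
where the norms and the connection $\nabla$ are those of $g$. In this section, $\nabla$ acts componentwise on vector-valued and matrix-valued tensors.

The next proposition turns a rough parametrization into an optimal one.

**Proposition 6.2.** *Let $o=0$, $R=1$, and let $\delta$ be below a dimensional constant. Suppose $\mathcal D(g_0,g)\le\frac12$ for some round $g_0$. Then there is a diffeomorphism $\Phi:M\to S$ with*
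$$\mathcal D(\Phi^*g_S,g)+\|\Phi-F\|_\infty+\|d(\Phi-F)\|_n+\|\nabla^2(\Phi-F)\|_n\le C\delta.$$

*Proof.* If $\delta=0$, take $\Phi=F$. Assume $\delta>0$. The metrics $g$ and $g_0$ are uniformly equivalent. So the Poincaré, Morrey and Hardy–Littlewood inequalities hold on $M$ with dimensional constants.

**Step 1: comparison of tangent planes.** With the notation of Section 4, define
$$\pi(x)=\frac{\Pi x}{|\Pi x|}\in S,\qquad\bar P=\Pi-\pi\otimes\pi,\qquad D=P-\bar P.$$
Thus $\bar P(x)$ is the projection onto $T_{\pi(x)}S$. We have $|\pi-x|\le C\delta$ and $d\pi=\bar P\,dF/|\Pi x|$. Hence $|\nabla\bar P|\le C$ and $|d\pi-dF|\le C(|D|+\delta)$.

In an orthonormal tangent frame,
$$\nabla_iQ=\sum_j(B_{ij}\otimes e_j+e_j\otimes B_{ij}).$$
Since $D=(Q-\Pi)-(x\otimes x-\pi\otimes\pi)$, the estimates (3.6) and (4.2) give
$$\|D\|_n+\|\nabla D\|_n\le C\delta.$$

**Step 2: a path of projections from $P$ to $\bar P$.** In this step, the balls $\mathbb B_s(x)$, the exponential map and the maximal operator $\mathcal M$ refer to $g_0$. Let $\rho$ be a smooth radial probability density supported in the unit ball of $\mathbb R^n$. For $0\le s\le1$ put
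$$D_s(x)=\int_{T_xM}D(\exp_xsv)\,\rho(v)\,dv.$$
This is smooth in $(x,s)$, and $D_0=D$. Define
$$m=\delta+\mathcal M|\nabla D|,\qquad m_s=\min\{m,\delta/s\}\ge\delta.$$
Then $\|m\|_n\le C\delta$. Direct integration, as in Hedberg's inequality, gives
$$\int_0^1m_s\,ds\le2\sqrt{\delta m}\le2m,\qquad\int_0^1m_s^2\,ds\le2\delta m. \tag{6.1}$$

Both $|\partial_sD_s|$ and $|\nabla D_s|$ are at most $C$ times the mean of $|\nabla D|$ over $\mathbb B_s(x)$. For $\nabla D_s$, this follows by differentiating along Killing fields, since the averaging commutes with rotations. Hence
$$|\partial_sD_s|+|\nabla D_s|\le Cm_s.$$

Fix a smooth $\chi:[0,1]\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi(1)=0$. Put $G_s=\bar P+\chi(s)D_s$, and let $s_0\le\frac12$.

* For $0<s\le s_0$, Poincaré's inequality shows that the mean of $|G_s(x)-P(y)|$ over $y\in\mathbb B_s(x)$ is at most $C(s_0+\delta)$.
* For $s\ge s_0$, we have $|G_s-\bar P|\le C\delta/s_0$.

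Choose first $s_0$ and then $\delta$ small. Then every symmetric matrix $G_s(x)$ is within $\frac14$ of an orthogonal projection of rank $n$.

Let $P_s$ be the spectral projection of $G_s$ for its $n$ eigenvalues in $[\frac34,\frac54]$. The Riesz integral over the circle $|z-1|=\frac12$ shows that $P_s$ is smooth, with first derivatives bounded by an absolute constant times those of $G_s$. Thus
$$P_0=P,\qquad P_1=\bar P,\qquad|\partial_sP_s|\le Cm_s,\qquad|\nabla P_s|\le C(1+m_s). \tag{6.2}$$

**Step 3: an almost closed coframe.** Write $'$ for $\partial_s$. Define $\mathbb R^N$-valued 1-forms $\theta_s$ by parallel transport:
$$\theta_s'=[P_s',P_s]\,\theta_s,\qquad\theta_0=dF.$$
The commutator is skew-symmetric, and $P_sP_s'P_s=0$. It follows that $\theta_s$ maps $(T_xM,g)$ isometrically onto the range of $P_s(x)$, that $\theta_s'=P_s'\theta_s$, and that $P_s\theta_s'=0$.

Put $T_s=P_s\nabla\theta_s$. Then $T_0=PA=0$. Differentiating $\theta_s=P_s\theta_s$ and $P_s\theta_s'=0$ along $M$ gives
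$$\nabla\theta_s=T_s+(\nabla P_s)\theta_s,\qquad P_s\nabla\theta_s'=-(\nabla P_s)P_s'\theta_s.$$
Therefore
$$P_sT_s'=P_sP_s'(\nabla P_s)\theta_s-(\nabla P_s)P_s'\theta_s.$$
Since $\partial_s|T_s|^2=2\langle T_s,P_sT_s'\rangle$, the estimates (6.1) and (6.2) give
$$|T_1|\le C\int_0^1m_s(1+m_s)\,ds\le Cm,\qquad|\theta_1-dF|\le C\sqrt{\delta m}.$$

Put $\theta=\theta_1$. It maps $T_xM$ isometrically onto $T_{\pi(x)}S\subset V$. From $d\pi=\bar P\,dF/|\Pi x|$ and $\bar P\theta=\theta$ we get $|\theta-d\pi|\le C\sqrt{\delta m}$. Moreover,
$$(\nabla_X\theta)(X')=T_1(X,X')-\langle d\pi(X),\theta(X')\rangle\,\pi.$$
Hence
$$\|\theta-dF\|_{2n}+\|\theta-d\pi\|_{2n}+\|\nabla\theta+\pi g\|_n\le C\delta. \tag{6.3}$$
Since $\pi g$ is symmetric, antisymmetrizing gives $\|d\theta\|_n\le C\delta$.

**Step 4: integration.** Apply Lemma 6.1 on $(M,g_0)$ to the $n+1$ components of $\theta$. We obtain a smooth map $\Psi:M\to V$ with
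$$\theta=d\Psi+Y,\qquad\|Y\|_\infty+\|\nabla Y\|_n\le C\delta.$$
Here we may use $\nabla$ in place of the connection of $g_0$, because their difference is bounded in $L^n$ and $\|Y\|_\infty\le C\delta$.

By (6.3), $\|d(\Psi-\pi)\|_{2n}\le C\delta$. After adding a constant to $\Psi$, Morrey's inequality gives $\|\Psi-\pi\|_\infty\le C\delta$.

Write $\Psi=r\Phi$ with $r=|\Psi|$. Since $\langle\pi,\theta\rangle=0$, we have $dr=\langle\Phi-\pi,\theta\rangle-\langle\Phi,Y\rangle$. Thus, pointwise,
$$|r-1|+|dr|+|\Phi-\pi|+|d\Phi-\theta|\le C\delta.$$
So $\Phi:M\to S$ is a local diffeomorphism. It is a diffeomorphism because $M$ is closed and connected and $S$ is simply connected. The metric $g_1=\Phi^*g_S$ satisfies $|g_1-g|\le C\delta$.

It remains to estimate second derivatives. We have $\|\nabla^2\Psi+\Phi g\|_n\le C\delta$ and
$$\nabla^2\Psi=r\nabla^2\Phi+dr\otimes d\Phi+d\Phi\otimes dr+\Phi\,\nabla^2r.$$
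Hence the part of $\nabla^2\Phi$ orthogonal to $\Phi$ has $L^n$ norm at most $C\delta$. This gives $\|\nabla g_1\|_n\le C\delta$. The part parallel to $\Phi$ equals $-\Phi g_1$, so $\|\nabla^2\Phi+\Phi g\|_n\le C\delta$. Comparing with $\nabla^2F=B-Fg$, and using (3.6) and (6.3), gives the remaining estimates. ∎

**Proof of Theorem D.** We use the flow of Section 5 to verify the hypothesis of Proposition 6.2. For $t\in[0,t_*]$, let $\hat F_t=(F_t-o(t))/R(t)$, with induced metric $\hat g_t$. Recall that $\delta(t)\le C\delta$. Call $t$ *good* if $\mathcal D(g_0,\hat g_t)\le\frac12$ for some round $g_0$.

*The time $t_*$ is good.* At that time the second fundamental form and its derivative are bounded by $C$. Let $\pi$ be the projection associated with $\hat F_{t_*}$ as in Step 1 above. Then $|\nabla^3(\pi-\hat F_{t_*})|\le C$ and $|\pi-\hat F_{t_*}|\le C\delta$. Interpolation along geodesics gives
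$$\|\pi-\hat F_{t_*}\|_{C^2}\le C\delta^{1/3}.$$
So $\pi$ is a diffeomorphism onto a unit sphere, and the pulled-back metric has $\mathcal D\le C\delta^{1/3}\le\frac12$.

*Goodness propagates.* If $t$ is good, Proposition 6.2 gives a round $g_1$ with $\mathcal D(g_1,\hat g_t)\le C\delta\le\frac14$. The family $\hat g_t$ is uniformly continuous in $C^1$. So there is $\tau_0>0$, depending on the flow but not on $t$ or $g_1$, such that $\mathcal D(g_1,\hat g_t)\le\frac14$ implies $\mathcal D(g_1,\hat g_{t'})\le\frac12$ whenever $|t-t'|\le\tau_0$.

After finitely many steps, $t=0$ is good. Let $\Phi$ be given by Proposition 6.2 at $t=0$, and put $\psi=F\circ\Phi^{-1}$. The connections of $g$ and $\Phi^*g_S$ differ by at most $C\delta$ in $L^n$, and $d(F-\Phi)$ is bounded. So the estimates of Proposition 6.2 also hold with respect to $\Phi^*g_S$. These are the asserted estimates for $\psi$. ∎

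## 7. Sharpness

**The range $p\ge n$.** We recall the standard neck example. Place spheres of radii $1$ and $2$ in $\mathbb R^{n+1}$ outside each other, at distance $r$. After magnification by $1/r$, they converge near the gap to two parallel hyperplanes. So they can be joined by an embedded neck of area $O(r^n)$ and curvature $O(1/r)$.

For $1\le p<n$ we get $\|\mathring A\|_p^p=O(r^{n-p})\to0$. However, both $\inf_\lambda\|h-\lambda g\|_p$ and the Hausdorff distance to every round sphere stay bounded away from zero. Thus neither estimate holds with $\|\mathring A\|_p$ for $p<n$.

**The growth in $p$.** The radial graph of $1+t\varphi$ over $\mathbb S^n$ has shape operator $I-t(\nabla^2\varphi+\varphi I)+O(t^2)$. So an inequality $\inf_\lambda\|h-\lambda g\|_p\le C_p\|\mathring A\|_p$ implies
$$\inf_{\mu\in\mathbb R}\|\nabla^2\varphi+(\varphi-\mu)g\|_p\le C_p\big\|\nabla^2\varphi-\tfrac1n(\Delta\varphi)g\big\|_p .$$
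This holds for all smooth $\varphi$, and hence for all $\varphi\in W^{2,p}(\mathbb S^n)$.

Let $\varrho$ be the distance to a fixed point. Take $\varphi=\varrho^2\log\varrho$ near that point, and smooth elsewhere. The trace-free Hessian is bounded, while $\Delta\varphi=2n\log\varrho+O(1)$. Comparing the set $\{\varrho\le e^{-p}\}$ with a fixed region away from the point shows that the left side is at least $cp$ for large $p$. Hence $C_p\ge cp$.

**The exponent in Theorem B.** Take $\varphi$ to be a spherical harmonic of degree two. Then $\delta$ and the Hausdorff distance to the nearest round sphere are both comparable to $|t|$. So the power $1$ of $\delta$ cannot be increased.
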